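\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand\pf{\begin{proof}}
\newcommand\epf{\end{proof}}
\newcommand{\yd}[1]{{}^{#1}_{#1}\mathcal{YD}}
\newcommand{\GK}{\operatorname{GK-dim}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\toba}{\mathscr{B}}
\newcommand{\ku}{\Bbbk}
\newcommand{\F}{\mathbb F}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
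\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Sb}{\mathbb S}
\newcommand{\Ab}{\mathbb A}
\newcommand{\Ss}{\mathcal S}
\newcommand{\ot}{\otimes}

\begin{document}

\title[Nichols algebras of finite GK-dimension over solvable groups]
{On Nichols algebras of finite Gelfand-Kirillov dimension over solvable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, in characteristic 0, the finite-dimensional semisimple Yetter-Drinfeld modules over an arbitrary solvable group whose Nichols algebras have finite GK-dimension. Every connected component is either of diagonal type with finite root system, or else gives one of the known finite-dimensional Nichols algebras. In particular, a finitely generated Nichols algebra of finite GK-dimension over a finite solvable group is the tensor product of a finite-dimensional one and a quantum affine space. The classification extends to all groups, except for simple components whose support generates a group with solvable radical equal to its hypercenter.
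\end{abstract}

\maketitle

\section*{Introduction}

\subsection{The context}
We work over an algebraically closed field $\ku$ of characteristic 0. To classify the pointed Hopf algebras of finite Gelfand-Kirillov dimension, one has first to decide when a Nichols algebra $\toba(V)$ over a group has finite $\GK$. Andruskiewitsch \cite{A} began this program for non-abelian nilpotent groups. His results require restrictions on the torsion, and several of them depend on conjectures.

For $V$ of diagonal type the answer is now known. Angiono and Garc\'ia Iglesias \cite{AGI} proved that $\GK\toba(V)<\infty$ exactly when the root system is finite, so that Heckenberger's list \cite{H} applies. Over non-abelian groups the available classifications concern finite \emph{dimension}. Heckenberger and Vendramin \cite{HV,HV2} treated semisimple modules that are not simple. Simple modules of prime dimension were treated by Heckenberger, Meir and Vendramin \cite{HMV}, and simple modules over finite solvable groups by Andruskiewitsch, Heckenberger and Vendramin \cite{AHV}.

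In the abelian case, passing from finite dimension to finite $\GK$ brings in important new examples, namely the positive parts of the generic quantum groups. It is natural to ask whether these have non-abelian analogues. We show that over solvable groups they have none.

\subsection{Solvable groups}
Let $V$ be finite-dimensional and semisimple. The problem reduces at once to the case when $V$ is connected and its support generates the group $G$. We obtain the following.

\begin{itemize}[leftmargin=*,label=$\circ$]
\item If $G$ is solvable and non-abelian, finite or not, then
\[
\GK\toba(V)<\infty \iff \dim\toba(V)<\infty,
\]
and the modules with this property are explicitly known. The same holds for any non-abelian $G$, provided that $V$ is not simple or that the solvable radical of $G$ is larger than the hypercenter. See Theorem \ref{thm:main}.

\medbreak
\item Hence we classify the Nichols algebras of finite $\GK$ of \emph{all} finite-dimensional Yetter-Drinfeld modules over finite solvable groups, and of the semisimple ones over arbitrary solvable groups. This includes all nilpotent groups, with no condition on the torsion. See Corollaries \ref{cor:solvable} and \ref{cor:finite}.
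\end{itemize}

The conjecture on racks of type C from \cite{A} follows as a by-product.

\subsection{The method}
The central case is that of a simple module, Theorem \ref{thm:simple}. Its root system has rank one and carries no information. We reduce modulo a prime and use two devices due to \cite{HMV,AHV}: a normal $p$-subgroup yields new primitive elements in characteristic $p$, and so does a relation that holds only modulo $p$. We do not use the classification theorems of those papers, which assume finite dimension.

These devices produce Nichols algebras of higher rank and finite $\GK$ in positive characteristic. To exploit them we need their Weyl groupoids to be finite. The difficulty is a hyperbolic groupoid of rank two, whose real roots are too sparse to contradict polynomial growth. In that situation the characters of $\toba(V)$ would be lacunary infinite products. A Casimir operator forces linear relations among their inverses, and the central limit theorem for toral automorphisms forbids such relations.

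\medbreak
Section \ref{sec:prelim} contains the general tools and Section \ref{sec:weyl} deals with Weyl groupoids. The classification is proved in Section \ref{sec:nichols}. The cases that we do not settle are described in Section \ref{sec:concl}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}
We denote by $\F$ an algebraically closed field of characteristic $p\geq 0$. Our reference for Nichols algebras is \cite{HS}. The hypercenter of a group $G$ is $Z^*(G)$. If $G$ is finite, then $O_p(G)$ is its largest normal $p$-subgroup, with $O_0(G)=\{e\}$.

Let $V\in\yd{\F G}$ and let $G_V$ be the subgroup generated by $\supp V$. The \emph{twist} $\vartheta$ is the natural automorphism that acts on $V_g$ as $g$. It satisfies
\begin{align}\label{eq:twist}
\vartheta_{V\ot W}=c^2\,(\vartheta_V\ot\vartheta_W).
\end{align}
On a finite-dimensional simple module $V$ it is a scalar, denoted $q_V$.

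Assume that $\dim V<\infty$. Then $\GK\toba(V)<\infty$ means that $\dim\toba^n(V)$ grows polynomially. If $V=V'\oplus V''$ in $\yd{\F G_V}$ and $c^2=\id$ on $V'\ot V''$, then $\toba(V)\simeq\toba(V')\ot\toba(V'')$. We call $V$ \emph{connected} if it has no non-trivial decomposition of this kind. If $V$ is semisimple over $G$, then it is semisimple over $G_V$, because its socle over $G_V$ is $G$-stable. Splitting repeatedly, we write a semisimple $V$ as a sum of \emph{connected components} $W$, each semisimple over $G_W$.

Let $\varLambda$ be the complexified Grothendieck ring of the finite-dimensional objects of $\yd{\F G}$; it is commutative. All $\N_0^\theta$-graded objects have finite-dimensional components. We write $[R]=\sum_\mu [R_\mu]t^\mu\in\varLambda[[t_1,\dots,t_\theta]]$, $|\mu|=\sum_i\mu_i$ and $R_{\leq n}=\bigoplus_{|\mu|\leq n}R_\mu$.

A \emph{tuple} is a family $M=(M_1,\dots,M_\theta)$ of finite-dimensional simple objects, identified with their direct sum. We grade $\toba(M)$ by $\deg M_i=\alpha_i$, the $i$-th standard basis vector, and set $q^\mu=\prod_i q_{M_i}^{\mu_i}$.

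\subsection{Subquotients}
The first lemma is standard.

\begin{lemma}\label{lem:prim}
Let $R$ be a Hopf algebra in $\yd{\F G}$ with $\GK R<\infty$, and let $P$ be a finite-dimensional subobject of primitive elements. If $M$ is a subfamily of the family of composition factors of $P$, then $\GK\toba(M)<\infty$.
\end{lemma}

\pf
Take a composition series $P_1\subset\dots\subset P_m=P$. Filter the Hopf subalgebra generated by $P$ by giving $P_i$ weight $m+i$. Products of two or more generators have weight $>2m$. Hence the associated graded Hopf algebra is the quotient of $T(\gr P)$ by a coideal contained in $T^{\geq2}(\gr P)$. It therefore maps onto $\toba(\gr P)\supseteq\toba(M)$.
\epf

Next we factorize $[R]$ according to slopes. Related constructions appear in \cite{GH,AAH}. A lattice vector is \emph{indivisible} if its coordinates are coprime.

\begin{lemma}\label{lem:rays}
Let $R$ be a connected $\N_0^\theta$-graded Hopf algebra in $\yd{\F G}$ and write $\log[R]=\sum_\mu L_\mu t^\mu$.
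\begin{enumerate}[leftmargin=*,label=\rm{(\alph*)}]
\item For every linear form $s$ on $\Q^\theta$ and every indivisible $\ell\in\N_0^\theta$ there are graded subobjects $R^s$ and $R^\ell$ of $R$, carrying structures of connected graded Hopf algebras, such that
\[
\log[R^s]=\sum_{s(\mu)=0}L_\mu t^\mu,\qquad \log[R^\ell]=\sum_{m\geq1}L_{m\ell}\,t^{m\ell}.
\]
In particular $[R]=\prod_\ell[R^\ell]$.
\item If $\dim R_{\leq n}$ grows polynomially, then
\begin{align}\label{eq:sparse}
\sum_\ell\log\dim R^\ell_{\leq n}=O(\log n).
\end{align}
\end{enumerate}
\end{lemma}

\pf
(a) For $a\in\Q$ put $s_a(\mu)=s(\mu)-a|\mu|$ and
\begin{align*}
K^{\geq a}&=\{b\in R:\Delta(b)\in R_{s_a\geq0}\ot R\},\qquad A^a=K^{\geq a}\cap R_{s_a=0},\\
K^{>a}&=\{b\in R:\Delta(b)\in(\F1\oplus R_{s_a>0})\ot R\}.
\end{align*}
These are graded subalgebras. Let $\delta$ be the component of $\Delta$ whose first factor lies in $R_{s_a=0}$. Coassociativity gives $\delta(K^{\geq a})\subseteq A^a\ot K^{\geq a}$. On $K^{\geq a}$ the map $\delta$ is coassociative, and it is multiplicative because all first factors have $s_a\geq0$.

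Thus $A^a$ is a connected graded Hopf algebra, and $K^{\geq a}$ is a left Hopf module over it with coinvariants $K^{>a}$. The fundamental theorem of Hopf modules gives $[K^{\geq a}]=[A^a][K^{>a}]$. In bounded degree only finitely many slopes $s(\mu)/|\mu|$ occur, and $K^{>a}$ agrees with $K^{\geq a'}$ for the next slope $a'$. Hence $[R]=\prod_a[A^a]$, and we take $R^s=A^0$. Applying the construction successively to the $\theta$ coordinate forms gives the $R^\ell$.

(b) Let $\nu$ be the number of $\ell$ with $R^\ell_{\leq n}\neq\F$. For suitable constants $C$ and $d$,
\[
2^\nu\leq\prod_\ell\dim R^\ell_{\leq n}\leq\dim R_{\leq n\nu}\leq C(1+n\nu)^d .
\]
So $\nu=O(\log n)$, and \eqref{eq:sparse} follows.
\epf

\subsection{The Casimir condition}
The following is the Casimir argument from the proof of the Weyl-Kac formula, carried out with Drinfeld's element. Compare \cite{F} for primitive relations.

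\begin{lemma}\label{lem:casimir}
Let $M$ be a tuple. The coefficient of $t^\mu$ in $[\toba(M)]^{-1}$ belongs to the span $\varLambda_\mu$ of the classes of the simple modules $S$ with $q_S=q^\mu$.
\end{lemma}

\pf
The Hopf algebra $H=\toba(M)\#\F G$ is $\N_0^\theta$-graded, and $\Ss^2=q^{-\mu}$ on $H_\mu$. Let $Y$ be a graded Yetter-Drinfeld module over $H$. It is also a graded object of $\yd{\F G}$, by means of the projection $H\to\F G$. Set
\[
\Omega(y)=q^\mu\,\Ss(y_{(-1)})\cdot y_{(0)},\qquad y\in Y_\mu .
\]
This operator commutes with graded morphisms, and the Yetter-Drinfeld condition shows that it is $H$-linear.

Assume that $\Omega=\id$, and choose $\mu$ with $Y_\mu\neq0$ and $|\mu|$ minimal. The coaction maps $Y_\mu$ to $\F G\ot Y_\mu$, so $\vartheta=q^\mu$ on $Y_\mu$. The module $I=H\ot_{\F G}Y_\mu$ is a graded Yetter-Drinfeld module over $H$ with coaction
\[
h\ot y\mapsto h_{(1)}y_{(-1)}\Ss(h_{(3)})\ot h_{(2)}\ot y_{(0)} .
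\]
It is generated by $Y_\mu$, so $\Omega=\id$ on $I$. Let $Y'$ and $Y''$ be the kernel and the cokernel of the natural morphism $I\to Y$. Then
\[
[Y]=[\toba(M)]\,[Y_\mu]t^\mu-[Y']+[Y''].
\]
Both $Y'$ and $Y''$ have $\Omega=\id$. They vanish in degree $\mu$, and in every degree $\nu$ with $|\nu|\leq|\mu|$ and $Y_\nu=0$. Start with the trivial module $Y=\F$ and iterate. This writes $1$ as the product of $[\toba(M)]$ and a series of the required form.
\epf

\subsection{Reflections}\label{subsec:refl}
We recall some facts from \cite{AHS} and \cite[Chapters 9, 13, 14]{HS}. Let $M$ be a tuple. For each $i$ there is an isomorphism of graded objects $\toba(M)\simeq K_i\ot\toba(M_i)$. For $j\neq i$, the component of $K_i$ of degree $\alpha_j+m\alpha_i$ is $(\ad M_i)^m(M_j)$. For $m=1$ it vanishes exactly when $c^2=\id$ on $M_i\ot M_j$; otherwise $i$ and $j$ are called \emph{adjacent}.

Assume that for each $j\neq i$ there is a largest $m=-a_{ij}$ for which this component is non-zero. The reflection $\mathcal R_i(M)$ is the tuple with entries $M_i^*$ and $(\ad M_i)^{-a_{ij}}(M_j)$. Let $s_i(\alpha_j)=\alpha_j-a_{ij}\alpha_i$, where $a_{ii}=2$. Then $\mathcal R_i^2(M)\simeq M$ and
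\begin{align}\label{eq:refl}
\toba(\mathcal R_i(M))\simeq K_i\ot\toba(M_i^*),
\end{align}
where the degrees of $K_i$ are transformed by $s_i$.

Assume that all iterated reflections exist. A sequence of reflections from a tuple $N$ to $M$ gives a product $w\in GL_\theta(\Z)$ of maps $s_i$. We call the basis $(w\alpha_1,\dots,w\alpha_\theta)$ a \emph{chamber} of $M$; its members are \emph{real roots}. The distance between chambers is measured by the number of reflections. In each chamber, every real root has coordinates of constant sign. A reflection changes the sign of just one pair $\pm\beta$. The Weyl groupoid is finite if and only if there are finitely many real roots, and then $-\alpha_1,\dots,-\alpha_\theta$ form a chamber in some order.

\subsection{The finite-dimensional examples}
We use the following parts of the classification by Heckenberger and Vendramin, which holds in any characteristic.

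\begin{theorem}\label{thm:HV} \cite[Theorem 2.1]{HV}, \cite[\S2]{HV2}
Let $M$ be a connected tuple with $\theta\geq2$ such that $G=G_M$ is not abelian. Then $\dim\toba(M)<\infty$ if and only if $M$ admits all reflections and has finitely many real roots. The tuples with this property are listed in loc.\ cit., and they satisfy the following.
\begin{enumerate}[leftmargin=*,label=\rm{(\alph*)}]
\item If $p\neq2,3$, then $\dim\toba(M)\leq d(\theta)$, a number depending only on $\theta$.
\item If $\theta=2$, then both supports have at most $4$ elements, and one of them has at most $2$.
\item If $\theta=2$ and $\supp M_2=\{e\}$, then $p=2$ and $|[G,G]|=3$. Moreover either $\dim M_2=1$ and $G$ acts on $M_2$ by a character of order $3$, or else $\dim M_2=2$ and $q_{M_1}=1$. \qed
\end{enumerate}
\end{theorem}

Part (a) is read off from the Hilbert series given there. For (c), put $z=e$ in the examples of \cite[\S1]{HV} that have a summand with central support $\{z\}$.

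\begin{example}\label{exa:list}
Let $\Aff(p,a)$ be the rack $\F_p$ with $x\triangleright y=(1-a)x+ay$. The following simple modules in characteristic 0 have finite-dimensional Nichols algebras; see \cite{AG,HLV,AHV} and the references therein.
\begin{itemize}[leftmargin=*,label=$\circ$]
\item The racks $\Aff(p,a)$ with the cocycle $-1$, where
\begin{align}\label{eq:affine}
(p,a)\in\{(3,2),(5,2),(5,3),(7,3),(7,5)\}.
\end{align}
The dimension is $12$, $1280$ or $326592$ according as $p=3$, $5$ or $7$.
\item A class of $3$-cycles in $\Ab_4$, with the cocycle $-1$ (dimension $72$), or with the cocycles of \cite{HLV} for which $q_V$ has order 3 (dimension $5184$).
\item The transpositions in $\Sb_4$, with the cocycle $-1$ or the Fomin-Kirillov cocycle (dimension $576$).
\item The $4$-cycles in $\Sb_4$, with the cocycle $-1$ (dimension $576$).
\end{itemize}
\end{example}

\section{Growth and Weyl groupoids}\label{sec:weyl}

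In this section $G$ is finite and $M$ is a tuple in $\yd{\F G}$ with $\GK\toba(M)<\infty$. Notice that there are only finitely many tuples of length $\theta$, up to isomorphism. A \emph{ray} of $M$ is an indivisible $\ell\in\N_0^\theta$ such that $\toba(M)^\ell\neq\F$.

\begin{lemma}\label{lem:transport}
\begin{enumerate}[leftmargin=*,label=\rm{(\alph*)}]
\item All iterated reflections $N$ of $M$ exist, and they satisfy $\GK\toba(N)<\infty$.
\item Let $w$ come from a sequence of reflections from $N$ to $M$. Then $\ell\mapsto\pm w\ell$ is a bijection from the rays of $N$ to those of $M$. The components of $\toba(M)^{\pm w\ell}$ have the same classes as those of $\toba(N)^\ell$ if the sign is $+$, and the dual classes if it is $-$.
\item There are $O(\log n)$ rays of norm $\leq n$ that are real roots, and every positive real root is a ray.
\item If there are finitely many real roots, then every ray $\ell$ is a real root, and $\toba(M)^\ell$ has the class of the Nichols algebra of a simple module.
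\end{enumerate}
\end{lemma}

\pf
The coefficient of $t^{\alpha_j+m\alpha_i}$ in $\log[\toba(M)]$ is $[(\ad M_i)^m(M_j)]$. If it never vanished, \eqref{eq:sparse} would fail. So $\mathcal R_i(M)$ exists, and its Nichols algebra grows polynomially by \eqref{eq:refl}. This gives (a), and taking logarithms in \eqref{eq:refl} gives (b). By (b), if $\beta$ is a positive real root, then $\toba(M)^\beta$ is non-zero in degree $\beta$. Thus (c) follows from \eqref{eq:sparse}. In (d), every ray changes sign on the way to the negative chamber, so it belongs to some chamber.
\epf

\subsection{Rank two}
Step 2 below is an analogue of Borel's theorem on linear relations among entire functions without zeros.

\begin{prop}\label{prop:rank2}
If $\theta=2$ and $M$ has infinitely many real roots, then $G_M$ is nilpotent and $O_p(G)\neq\{e\}$.
\end{prop}

\pf
Put $R=\toba(M)$.

\medbreak
\emph{Step 1. The shape of $[R]$.}
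The sequence of alternating reflections of $M$ is periodic. A period gives $w\in GL_2(\Z)$ that has finitely many orbits on the real roots, so $w$ has infinite order. Passing to a power, we may assume that
\[
\det w=1,\qquad \operatorname{tr}w\geq2,\qquad w\equiv\id \bmod |G|.
\]
If $w$ were unipotent, then the orbit of some $\alpha_i$ would grow linearly, against Lemma \ref{lem:transport}(c). So $w$ has irrational eigenvalues $\lambda^{\pm1}$, $\lambda>1$. Hence $\langle w\rangle$ acts freely on the lines of $\Q^2$, and $\|w^k\ell\|\asymp\lambda^{|k|}$ for each ray $\ell$.

By Lemma \ref{lem:transport}(b), $w$ permutes the rays up to sign. For fixed $m$, the orbit of a ray $\ell$ contributes at least
\[
\big(2\log n/\log\lambda-O(1)\big)\log\dim R^\ell_{\leq m}
\]
to the sum \eqref{eq:sparse}. Therefore the rays form finitely many orbits, and every $R^\ell$ is finite-dimensional.

\medbreak
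\emph{Step 2. Linear independence.}
Let $h\in G$ be $p$-regular. For $Y\in\yd{\F G}$ consider
\[
\sum_{g\in C_G(h)}\operatorname{tr}(h\,|\,Y_g)\,g\ \in Z(\C\, C_G(h)),
\]
where $\operatorname{tr}$ is the Brauer character (the ordinary one if $p=0$). This element is multiplicative in $Y$, because summands $Y_a\ot Y'_b$ that are moved by $h$ contribute nothing. Composing with the characters of $Z(\C\, C_G(h))$, we get finitely many algebra maps $\varphi:\varLambda\to\C$. They satisfy $\varphi[Y^*]=\overline{\varphi[Y]}$. They span the dual of $\varLambda$, since $[Y]$ is determined by the Brauer characters of the $C_G(g)$-modules $Y_g$.

Let $J$ be the set of pairs $j=(\varphi,\zeta)$, where $\zeta\in\C^2$ is a pair of $|G|$-th roots of unity. Set
\[
u_j(t)=\sum_\mu\varphi[R_\mu]\,\zeta^\mu t^\mu=\prod_\ell P_{j,\ell}(t^\ell),
\qquad
P_{j,\ell}(y)=\sum_m\varphi[R^\ell_{m\ell}]\,\zeta^{m\ell}y^m .
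\]
By Step 1 only finitely many polynomials $P_{j,\ell}$ occur, and the products converge on the open unit polydisc. We claim that \emph{the distinct series among the $u_j^{-1}$ are linearly independent over $\C$.}

Fix $i,j$ with $u_i\neq u_j$. Let $\T$ be the torus $|z_1|=|z_2|=1$ with its Haar probability measure. We let $w$ act on it by $(wz)^\mu=z^{w\mu}$. Define
\[
f_\ell(z)=\log|P_{i,\ell}(z^\ell)|-\log|P_{j,\ell}(z^\ell)|\ \in L^2(\T).
\]
The Fourier series of $f_\ell$ is supported on $\Z\ell$. By Lemma \ref{lem:transport}(b) and the congruence imposed on $w$, we have $f_{\pm w\ell}=f_\ell\circ w$.

Some $f_\ell$ is not constant. Indeed, a finite-dimensional connected graded Hopf algebra has a one-dimensional top component, and multiplication into it is a perfect pairing \cite[\S4.4]{HS}. So if $d\ell$ is the top degree of $R^\ell$, then on the unit circle $P_{j,\ell}(y)^2$ is a constant multiple of $y^d|P_{j,\ell}(y)|^2$. If $f_\ell$ is constant, then $P_{i,\ell}^2$ and $P_{j,\ell}^2$ are proportional. Both polynomials have constant term 1, whence $P_{i,\ell}=P_{j,\ell}$. This cannot hold for all $\ell$.

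Let $f$ be the sum of the $f_\ell$ over representatives of the orbits of rays, and let $f_0=f-\int f$. Then $f_0\neq0$. The functions $f_0\circ w^k$, $k\in\Z$, have pairwise disjoint Fourier supports. By the central limit theorem for hyperbolic toral automorphisms \cite{L}, if $\psi$ is a real partial sum of the Fourier series of $f_0$, then
\[
(2K+1)^{-1/2}\sum_{|k|\leq K}\psi\circ w^k
\]
converges in law to the centered normal distribution of variance $\|\psi\|_2^2$. By orthogonality, replacing $\psi$ by $f_0$ changes this expression by a function of norm $\|f_0-\psi\|_2$, for every $K$. So the same limit theorem holds for $f_0$, with positive variance.

Now put $r=\exp(-\lambda^{-K})$ and $X_K(z)=\log|u_i(rz)/u_j(rz)|$. Then
\begin{align}\label{eq:birkhoff}
\Big\|X_K-\sum_{|k|\leq K}f\circ w^k\Big\|_2=O(1).
\end{align}
To see this, note that $a\mapsto\log|1-ay|$ is H\"older continuous of exponent $1/2$, as a map from a bounded subset of $\C$ to $L^2$ of the unit circle. For $|a|,|b|\leq1$ this follows from $\sum_m|a^m-b^m|^2/m^2=O(|a-b|)$, and the case $|a|\geq1$ reduces to it by $a\mapsto1/\bar a$. The factor of the ray $\ell'=\pm w^k\ell$ is evaluated on the circle of radius $\rho=r^{|\ell'|}$. We have $1-\rho=O(\lambda^{|k|-K})$ for $|k|\leq K$, and $\rho\leq\exp(-c\lambda^{|k|-K})$ for $|k|>K$, with $c>0$. Comparing with $\rho=1$ in the first case and with $\rho=0$ in the second, we get errors whose sum is bounded independently of $K$. This proves \eqref{eq:birkhoff}.

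Thus $X_K$, suitably translated and divided by $\sqrt K$, converges in law to a continuous distribution. Consequently, for every $C$ the measure of $\{|X_K|\leq C\}$ tends to 0.

Suppose that there is a non-trivial linear relation among distinct $u_j^{-1}$. Wherever all its terms are finite, the two largest have comparable absolute values. So there is $C$, independent of $K$, such that the finitely many sets $\{|X_K|\leq C\}$ attached to the pairs $i,j$ cover almost all of $\T$. This is impossible for large $K$, and the claim is proved.

\medbreak
\emph{Step 3. Conclusion.}
The space $\varLambda_\mu$ of Lemma \ref{lem:casimir} depends only on $\mu$ modulo $|G|$. Given $a=\sum a_\mu t^\mu\in\varLambda[[t_1,t_2]]$, put $a_j=\sum\varphi(a_\mu)\zeta^\mu t^\mu$. By finite Fourier inversion, the condition
\begin{align}\label{eq:cas}
a_\mu\in\varLambda_\mu\quad\text{for all }\mu
\end{align}
is equivalent to a system of equations $\sum_{j\in J}c_ja_j=0$ with $c_j\in\C$. It holds for $a=[R]^{-1}$. By Step 2, in each equation the $c_j$ add up to zero over every class of indices with the same $u_j$. Hence \eqref{eq:cas} holds for $a=[R]^k$, for all $k\in\Z$.

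The coefficient of $t^\mu$ in $[R]^k$ is a polynomial in $k$. Its coefficient of $k^{|\mu|}$ is $[M_1]^{\mu_1}[M_2]^{\mu_2}/\mu_1!\mu_2!$. We conclude that $q^\mu$ is the only eigenvalue of $\vartheta$ on any tensor product of $\mu_1$ copies of $M_1$ and $\mu_2$ copies of $M_2$.

Let $m$ be the $p$-part of $|G|$, with $m=1$ if $p=0$. Then $\vartheta^m$ is a scalar on each such product. Any $g\in G_M$ can be written as $x_1\cdots x_n$, where the $x_i$ lie in $\supp M$ and exhaust it. The map $\vartheta^m$ sends the tensors of multidegree $(x_i)_i$ to those of multidegree $(g^mx_ig^{-m})_i$. So $g^m$ is central in $G_M$, and $G_M$ is nilpotent.

If $O_p(G)=\{e\}$, then the order of the nilpotent normal subgroup $G_M$ is invertible in $\F$. Then $\vartheta$ is the scalar $q_{M_1}q_{M_2}$ on $M_1\ot M_2$, and $c^2=\id$ there by \eqref{eq:twist}. So the only real roots are $\pm\alpha_1,\pm\alpha_2$, a contradiction.
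\epf

\subsection{Arbitrary rank}

\begin{prop}\label{prop:weyl}
If $O_p(G)=\{e\}$, then $M$ has finitely many real roots.
\end{prop}

\pf
We may assume that $M$ is connected; then so are its finitely many iterated reflections $N$. By Proposition \ref{prop:rank2}, each pair $(N_i,N_j)$ has finitely many real roots. Suppose that $M$ has infinitely many.

\begin{claim}\label{cl:span}
Let $\varPhi_N$ be the union of the chambers of $N$ at distance $\leq\theta$ from the standard one. If $S\subsetneq\R^\theta$ is a subspace, then $\varPhi_N\setminus S$ spans $\R^\theta$.
\end{claim}

Let $\gamma_0\in S$ be a member of the standard chamber. Choose a shortest path $\gamma_0,\dots,\gamma_m$ of adjacent members with $\gamma_m\notin S$. The reflection at $\gamma_m$ replaces $\gamma_{m-1}$ by $\gamma'=\gamma_{m-1}+a\gamma_m\notin S$, where $a>0$. If $m=1$, then $\gamma_0$ is in the span of $\gamma_1$ and $\gamma'$.

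If $m>1$, then $\gamma_0,\dots,\gamma_{m-2}$ and their modules are unchanged. Moreover $\gamma_{m-2}$ is adjacent to $\gamma'$. Otherwise it would be adjacent to neither $\gamma'$ nor $-\gamma_m$, and reflecting back it would not be adjacent to $\gamma_{m-1}$. So the path has become shorter, and the claim follows by induction.

\begin{claim}\label{cl:wall}
Every real root $\beta$ belongs to infinitely many distinct chambers $C_0,C_1,\dots$ such that the distance from $C_n$ to $C_{n+1}$ is bounded independently of $n$ and $\beta$.
\end{claim}

Take $C_0\ni\beta$ and a linear form $s$ that vanishes on $\beta$ and is positive on the other members of $C_0$. Suppose that $C_n$ has a member $\gamma$ with $s(\gamma)>0$, and that the pair corresponding to $\beta,\gamma$ has $m$ positive real roots. Then $m-1$ alternating reflections, starting at $\gamma$, lead to a chamber $C_{n+1}$ that again contains $\beta$. The roots that become negative have the form $a\beta+b\gamma$ with $b>0$, so $s$ is positive on them. Hence no sign change is ever undone, and the $C_n$ are distinct.

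If the process stopped at $C_n$, then every real root with $s>0$ would be negative for $C_n$. There are infinitely many such roots, all positive for $C_0$, whereas only finitely many have changed sign. The claim follows.

\medbreak
By Claim \ref{cl:span} and compactness there is $c>0$ with the following property. For every $N$ and every linear endomorphism $w$ of $\R^\theta$, some basis contained in $\varPhi_N$ consists of vectors $\gamma$ with $\|w\gamma\|\geq c\|w\|$.

By Claim \ref{cl:wall} there is $A$ such that, for each real root $\beta$ and all large $h$, some chamber containing $\beta$ has a matrix $w$ with $h\leq\|w\|\leq Ah$. Hence $\beta$ is a linear combination of $\theta$ real roots with norms in $[ch,A'h]$, with coefficients in a fixed finite set. Here $A'$ does not depend on $\beta$. As there are infinitely many $\beta$, the number of real roots with norm in $[ch,A'h]$ tends to infinity with $h$. This contradicts Lemma \ref{lem:transport}(c).
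\epf

\section{Nichols algebras}\label{sec:nichols}

\subsection{A family of diagonal type in positive characteristic}
For $k=1$ and finite dimension, the next lemma is contained in \cite{HW}; see also \cite{HMV}. We give a direct argument based on root multiplicities, in the spirit of \cite{HZ}.

\begin{lemma}\label{lem:star}
Let $p>0$ and let $G=\langle g\rangle$ be finite of order prime to $p$. Let $M=\F x\oplus\F u_1\oplus\dots\oplus\F u_k$, $k\geq1$, where
\[
\deg x=g,\quad g\cdot x=qx,\qquad \deg u_i=e,\quad g\cdot u_i=a_iu_i,\quad a_i\neq1 .
\]
Assume that the multiset of the $a_i$ is stable under $a\mapsto a^p$ and that $\GK\toba(M)<\infty$. Then either
\begin{enumerate}[leftmargin=*,label=\rm{(\roman*)}]
\item $k=1$, $q=-1$ and $(p,a_1)$ is as in \eqref{eq:affine}; or else
\item $p=k=2$, $q^3=1$ and $a_1$, $a_2$ are the primitive cube roots of unity.
\end{enumerate}
\end{lemma}

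\pf
Let $U=\bigoplus_i\F u_i$, so that $\toba(U)=\F[u_1,\dots,u_k]/(u_i^p)$. The coinvariants $K$ of $\toba(M)\to\toba(U)$ form a Hopf algebra in the category of Yetter-Drinfeld modules over $\toba(U)\#\F G$. Write $K_{\nu,n}$ for its component of degree $\nu$ in the $u_i$ and $n$ in $x$.

The part with $n=1$ is spanned by the primitive elements $y_\nu=(\ad u)^\nu x$, $0\leq\nu_i<p$. From $u_ig-gu_i=(1-a_i)u_ig$ we get the coaction, in multi-index notation:
\[
y_\nu\mapsto\sum_{j\leq\nu}\binom{\nu}{j}(1-a)^ju^jg\ot y_{\nu-j}.
\]
In particular the $y_\nu$ are non-zero. Identify $y_\nu\ot y_{\nu'}$ with the monomial $\xi^\nu\eta^{\nu'}$. Then the braiding of $K$ is $q$ times the substitution
\[
\xi_i\mapsto(1-a_i)\xi_i+\eta_i,\qquad\eta_i\mapsto a_i\xi_i,
\]
whose eigenvalues are $1$ and $b_i:=-a_i$. Fix $\nu$ with all $\nu_i<p$ and put $A=\prod_i(\nu_i+1)$. In total $u$-degree $\nu$ the braiding has the $A$ eigenvalues $qb^j$, $0\leq j\leq\nu$. So $\dim K_{\nu,2}$, being at least the rank of $\id+c$, is at least the number of $j$ with $qb^j\neq-1$.

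On the other hand, by Proposition \ref{prop:weyl} and Lemma \ref{lem:transport}(d), all components of all $\toba(M)^\ell$ have dimension $\leq1$. In the factorization of $[K]$, the degree $(\nu,2)$ therefore receives at most 1 from each unordered pair $\{j,\nu-j\}$, and at most 1 more if $(\nu,2)$ is indivisible. Hence $\dim K_{\nu,2}\leq\lfloor A/2\rfloor+1$, and
\begin{align}\label{eq:count}
\big|\{j:0\leq j\leq\nu,\ qb^j=-1\}\big|\geq\lfloor(A-1)/2\rfloor .
\end{align}

\emph{Let $p$ be odd and all $a_i=-1$.} Taking $\nu=(2,0,\dots,0)$ gives $q=-1$. Then every reflection preserves the Dynkin diagram. The Cartan matrix has entries $1-p$ from $u_i$ to $x$ and $-1$ from $x$ to $u_i$. It is of finite type only for $p=3$ and $k=1$.

\emph{Let $p$ be odd and $a_1\neq-1$.} Then $b_1$ has order $m\geq3$. If $k\geq2$, take $\nu=(2,2,0,\dots,0)$. There is at most one solution for each $j_2$, while \eqref{eq:count} requires four solutions. So $k=1$, whence $a_1\in\F_p$, $m\mid p-1$ and $p\geq5$. Take $\nu=p-1$. The number of solutions is $(p-1)/m+1$ if $q=-1$, and at most $(p-1)/m$ otherwise. It must be at least $(p-1)/2$. So $q=-1$ and $(p,m)=(5,4)$ or $(7,3)$, which gives \eqref{eq:affine}.

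\emph{Let $p=2$.} If some $a_i=a$ has order $\geq5$, then $a,a^2,a^4$ are three distinct members of the multiset. Let $\nu$ be 1 at these places and 0 elsewhere. By \eqref{eq:count}, three of $1,a,\dots,a^7$ coincide, which is absurd. So the $a_i$ are primitive cube roots $\omega^{\pm1}$, with equal multiplicities. If $k\geq4$, let $\nu$ be 1 at four places carrying $\omega,\omega,\omega^{-1},\omega^{-1}$. The values $b^j$ then have multiplicities $6,5,5$, while \eqref{eq:count} requires 7. So $k=2$, and $\nu=(1,1)$ gives $q^3=1$.
\epf

\subsection{Simple modules over finite groups}
In this subsection $G$ is a finite non-abelian group generated by a conjugacy class $X$. Then $|X|\geq3$. Also $G$ is not nilpotent, because its abelianization is cyclic.

\begin{lemma}\label{lem:pair}
Let $M_1,M_2\in\yd{\F G}$ be simple with $\supp M_1=X$ and $\GK\toba(M_1\oplus M_2)<\infty$. Then $|\supp M_2|\leq2$. If $\supp M_2=\{e\}$ and $G$ acts non-trivially on $M_2$, then the conclusion of Theorem \ref{thm:HV}(c) holds.
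\end{lemma}

\pf
If $c^2=\id$ on $M_1\ot M_2$, then $\supp M_2$ is central; if moreover $\supp M_2=\{e\}$, then the action on $M_2$ is trivial. Otherwise Theorem \ref{thm:HV} applies, by Proposition \ref{prop:rank2}.
\epf

We now fix a simple $V\in\yd{\ku G}$ with support $X$ and $\GK\toba(V)<\infty$. We also fix $x\in X$ and put $q=q_V$.

Given any prime, $V$ has a graded $G$-stable lattice over a discrete valuation ring $\mathfrak o\subset\ku$ of that residue characteristic. Let $\F$ be an algebraic closure of the residue field. We denote the reduction of the lattice by $V_\F$, and that of a scalar by a bar. The $\mathfrak o$-subalgebra of $\toba(V)$ generated by the lattice is free in each degree. Its reduction $B_\F$ is a graded Hopf algebra in $\yd{\F G}$ with the same Hilbert series as $\toba(V)$.

\begin{lemma}\label{lem:jump}
Assume that $\dim V_x=1$, and let $\chi$ be the character by which $C_G(x)$ acts on $V_x$. The following holds for the reduction at any prime.
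\begin{enumerate}[leftmargin=*,label=\rm{(\roman*)}]
\item Let $n\geq2$ be minimal with $1+\bar q+\dots+\bar q^{\,n-1}=0$. If $x^n$ has at least three conjugates, then $1+q+\dots+q^{n-1}=0$.
\item Let $y\in X\setminus\{x\}$ satisfy $xyx=yxy$, and put $z=(xy)^3x^{-6}$. If $xy$ has at least three conjugates and $q^3\chi(z)$ reduces to $-1$, then $q^3\chi(z)=-1$.
\end{enumerate}
\end{lemma}

\pf
The lattice in $V^{\ot n}$ is a direct sum of pieces $T$ indexed by the braid group orbits in $X^n$, and the quantum symmetrizer preserves each piece. If $T$ injects into $\toba^n(V)$, then its reduction therefore injects into $B_\F$. Suppose that this reduction contains a non-zero primitive element of $T(V_\F)$, with $n\geq2$. By Lemmas \ref{lem:prim} and \ref{lem:pair}, the $G$-degree of that element has at most two conjugates.

For (i), apply this to $V_x^{\ot n}$. For (ii), apply it to the orbit of $(y,x)$, which has three elements. On this piece $c^3$ is the scalar by which $(yxy^{-1})xy=(xy)^3x^{-3}$ acts on $V_x$. Hence $\det(\id+c)=1+q^3\chi(z)$ there.
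\epf

\begin{theorem}\label{thm:simple}
Let $G$ be a finite non-abelian group such that $G/Z^*(G)$ has a non-trivial solvable normal subgroup. Let $V\in\yd{\ku G}$ be simple with $G_V=G$. Then $\GK\toba(V)<\infty$ if and only if $V$ is, as a braided vector space, one of those in Example \ref{exa:list}.
\end{theorem}

\pf
Assume that $\GK\toba(V)<\infty$ and keep the notation above. Choose a prime $p$ with $O_p(G/Z^*(G))\neq\{e\}$. The preimage of this subgroup in $G$ is nilpotent, so $\varGamma=O_p(G)$ is not contained in $Z^*(G)$. That is, some chief factor of $G$ inside $\varGamma$ is not central.

Put $\overline G=G/\varGamma$ and $D=[G,G]$. Then $G=D\langle x\rangle$, the group $D$ is transitive on $X$, and $C_G(x)=\langle x\rangle C_D(x)$. The endomorphism $x-1$ of $D^{\rm ab}$ is surjective, hence bijective. Thus
\begin{align}\label{eq:noncentral}
\text{no chief factor of $G$ inside $D^{\rm ab}$ is central.}
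\end{align}

\emph{Step 1. New primitive elements.}
Reduce at $p$. Filter $B_\F\#\F G$ by the powers of the Hopf ideal generated by $V_\F$ and the elements $\gamma-1$, $\gamma\in\varGamma$. The associated graded Hopf algebra is $R\#\F\overline G$, where $R$ is a connected graded Hopf algebra in $\yd{\F\overline G}$. The filtration respects the original grading, so $\GK R<\infty$.

In original degree 1, the primitive elements of $R$ include the module of $\varGamma$-coinvariants $H_0(\varGamma,V_\F)$. It is non-zero because $\varGamma$ is a $p$-group. Let $M_0$ be one of its composition factors. The support of $M_0$ is the image $\overline X$ of $X$, and $q_{M_0}=\bar q$.

In original degree 0, the primitive elements include $\bigoplus_n(\varGamma_n/\varGamma_{n+1})\ot_{\F_p}\F$, where the $\varGamma_n$ are the dimension subgroups of $\varGamma$ in characteristic $p$ \cite{Q}. This module has support $\{e\}$. Let $U_1,\dots,U_k$ be its non-trivial composition factors. They are the constituents over $\F$ of the non-central chief factors of $G$ inside $\varGamma$. So $k\geq1$ and the family is stable under Frobenius. By Lemma \ref{lem:prim},
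\[
M=(M_0,U_1,\dots,U_k)\quad\text{satisfies}\quad\GK\toba(M)<\infty .
\]

\emph{Step 2. The group $D$.}
We shall use Taussky's theorem: a non-abelian $2$-group whose abelianization has order 4 is dihedral, semidihedral or generalized quaternion \cite[III.11.9]{Hu}. Among these groups only $Q_8$ has an automorphism of order 3.

Suppose first that $\overline G$ is abelian. Then $D\leq\varGamma$, and $\overline G$ is cyclic of order prime to $p$. By Lemma \ref{lem:star} there is exactly one non-central chief factor inside $\varGamma$, and by \eqref{eq:noncentral} it is $D^{\rm ab}$. A $p$-group with cyclic abelianization is cyclic. So there are two possibilities:
\begin{enumerate}[leftmargin=*,label=\rm{(\Alph*)}]
\item $|D|=p$, $X\simeq\Aff(p,a)$ with $(p,a)$ as in \eqref{eq:affine}, and $\bar q=-1$;
\item $p=2$, $D$ is the Klein group or $Q_8$, $x$ acts on $D$ with order 3, and $\bar q^{\,3}=1$.
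\end{enumerate}

Suppose next that $\overline G$ is not abelian. We claim that $k=1$. Otherwise apply Lemma \ref{lem:rays} to $\toba(M_0\oplus U_1\oplus U_2)$ and the form $s(\mu)=\mu_0-\mu_1-\mu_2$. The two lowest components of positive degree of the resulting Hopf algebra are primitive, and have the classes $[(\ad U_i)(M_0)]\neq0$, $i=1,2$. Both have support $\overline X$. This contradicts Lemmas \ref{lem:prim} and \ref{lem:pair}.

Now apply Lemma \ref{lem:pair} to $(M_0,U_1)$. We get $p=2$ and $|[\overline G,\overline G]|=3$. A character of order 3 is not stable under Frobenius, so $\dim U_1=2$ and $\bar q=1$. Thus there is exactly one non-central chief factor inside $\varGamma$. It has order 4, and $D$ acts non-trivially on it.

The subgroup $E=D\cap\varGamma$ has index 3 in $D$, and it contains $[\varGamma,G]\neq\{e\}$. Since $D$ acts trivially on $D^{\rm ab}$, \eqref{eq:noncentral} shows that $|D^{\rm ab}|=3$. So an element of order 3 in $D$ has no non-trivial fixed points on $E^{\rm ab}$. Hence no chief factor inside $E^{\rm ab}$ is central, and $|E^{\rm ab}|=4$. It follows that $E$ is the Klein group or $Q_8$, and that $D$ is $\Ab_4$ or $SL_2(\F_3)$. In both cases $\Aut D\simeq\Sb_4$. The element $x$ induces an odd permutation, as it inverts $D^{\rm ab}$. This gives two more possibilities, both with $p=2$ and $\bar q=1$:
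\begin{enumerate}[leftmargin=*,label=\rm{(\Alph*)},start=3]
\item $x$ induces a transposition;
\item $x$ induces a $4$-cycle.
\end{enumerate}

In all four cases $C_D(x)$ is cyclic. So $C_G(x)$ is abelian and $\dim V_x=1$. The braiding is determined by $D$, the action of $x$ on it, the scalar $q$ and the restriction of $\chi$ to $C_D(x)$.

\medbreak
\emph{Step 3. The character $\chi$.}

(A) Here $C_D(x)$ is trivial, and $-q$ has order $n=p^r$ for some $r\geq0$. Suppose that $r>0$. The element $x^n$ acts on $D$ by $a^n=a\neq1$, so it has $p$ conjugates. Lemma \ref{lem:jump}(i) at the prime 2 gives $q^n=1$, which is false. Thus $q=-1$.

(B) Here $X$ is isomorphic to a class of $3$-cycles in $\Ab_4$. Any $y\neq x$ in $X$ satisfies $xyx=yxy$. Both $xy$ and $x^2$ have at least four conjugates. The element $z=(xy)^3x^{-6}$ generates $C_D(x)$. Indeed, for $D=Q_8$ this can be checked in $SL_2(\F_3)$, where two distinct conjugate elements of order 3 have a product of order 6.

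Lemma \ref{lem:jump}(ii) at the prime 2 gives $q^3\chi(z)=-1$. So $q^6=1$, and $q$ determines $\chi$. Lemma \ref{lem:jump}(i) with $n=2$ excludes $q=1$ at the prime 2, and excludes $q$ of order 6 at the prime 3. There remain $q=-1$ and $q$ of order 3, with one braided vector space for each value. These are necessarily the ones in Example \ref{exa:list}.

(C) The element $x$ inverts a subgroup $C\leq D$ of order 3. Suppose that $D=SL_2(\F_3)$, with central involution $\epsilon$. Then $x$ also inverts an element of order 4 of $Q_8$, so $\epsilon x\in X$. The sets $Cx$ and $\epsilon Cx$ are two conjugacy classes of the group that they generate. They have three elements each and do not commute. Choose simple submodules of $V$ over that group with these supports. They contradict Proposition \ref{prop:rank2} and Theorem \ref{thm:HV}(b).

So $D=\Ab_4$, and $X$ is the rack of transpositions in $\Sb_4$. Case (A), applied to the subrack $Cx$, gives $q=-1$. The two characters of $C_D(x)\simeq\Z/2$ give the two examples.

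(D) Here $C_D(x)$ is cyclic of order $|D|/6$. So $|X|=6$, and $X$ is the rack of $4$-cycles in $\Sb_4$. As $x^2$ has at least three conjugates, Lemma \ref{lem:jump}(i) at the prime 2 gives $q=-1$. Take $y\in X$ that does not commute with $x$. Then $xyx=yxy$, and $xy$ induces a $3$-cycle. The element $z\in C_D(x)$ has non-trivial image in $\Sb_4$, so it generates $C_D(x)$. Lemma \ref{lem:jump}(ii) at the prime 2 gives $\chi(z)=1$. This is the constant cocycle $-1$.
\epf

\subsection{The classification}
We now allow arbitrary groups.

\begin{theorem}\label{thm:main}
Let $V\in\yd{\ku G}$ be finite-dimensional, semisimple and connected, with $G=G_V$ non-abelian. If $V$ is simple, assume also that $G/Z^*(G)$ has a non-trivial solvable normal subgroup; this is automatic if $G$ is solvable. Then the following are equivalent:
\begin{enumerate}[leftmargin=*,label=\rm{(\roman*)}]
\item $\GK\toba(V)<\infty$;
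\item $\dim\toba(V)<\infty$;
\item $V$ is as in Example \ref{exa:list}, or is one of the tuples listed in \cite{HV,HV2}.
\end{enumerate}
\end{theorem}

\pf
Only (i) $\Rightarrow$ (iii) needs a proof. The center of $G$ is the kernel of the action on the finite set $\supp V$, so it has finite index. By Schur's theorem $D=[G,G]$ is finite. As $G$ is finitely generated, it has a torsion-free central subgroup $Z$ of finite index. Since $Z\cap D=\{e\}$, the quotient map by any subgroup of $Z$ is injective on $D$ and on each conjugacy class.

\emph{Let $V$ be simple.} Then $G$ is not nilpotent, so $G/Z^*(G)\neq\{e\}$. This justifies the remark on solvable groups. Fix $x\in\supp V$, and put $q=q_V$ and $m=|D|\,[G:Z]$. If $g$ is a product of $n$ elements of $\supp V$, then $g\in x^nD$, and so $g^m=x^{nm}$. Hence $\vartheta^m=q^{n^2m}$ on $V^{\ot n}$.

Suppose that $q$ is not a root of unity. Then $q^n$ is not an eigenvalue of $\vartheta$ on $V^{\ot n}$ for $n\geq2$. The coefficient of $t^n$ in $[\toba(V)]^{-1}$ is a combination of composition factors of $V^{\ot n}$. So Lemma \ref{lem:casimir} gives $[\toba(V)]^{-1}=1-[V]t$. Then $\toba(V)=T(V)$, against (i).

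Thus $q$ is a root of unity. The central subgroup $\langle x^m\rangle\leq Z$ has finite index in $G$ and acts through powers of $q$. So a subgroup of finite index of $Z$ acts trivially on $V$. Theorem \ref{thm:simple} applies to the finite quotient by this subgroup.

\emph{Let $V=M_1\oplus\dots\oplus M_\theta$ with $\theta\geq2$.} Put $d=d(\theta)$, as in Theorem \ref{thm:HV}(a). The $M_i$ are defined over a finitely generated subring $A\subset\ku$ in which $6\,[G:Z]$ is invertible. After inverting finitely many more elements, reduction modulo any maximal ideal preserves the absolute simplicity of the $M_i$, their adjacency, and the rank of the quantum symmetrizer in degree $d$.

Choose a maximal ideal. Its residue field is finite, say with $Q$ elements and of characteristic $p>3$. The reduced tuple $\overline M$ has $\GK\toba(\overline M)<\infty$, because ranks do not increase under specialization. The group $Z$ acts on each $\overline M_i$ by scalars in the residue field. Hence $\overline M$ is a connected tuple over $G/Z^{Q-1}$, a finite non-abelian group of order prime to $p$. By Proposition \ref{prop:weyl} and Theorem \ref{thm:HV}, $\dim\toba(\overline M)\leq d$. So $\toba^d(\overline M)=0$, and therefore $\toba^d(V)=0$. Now (iii) follows from Theorem \ref{thm:HV}.
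\epf

\begin{coro}\label{cor:solvable}
Let $G$ be a solvable group and let $V\in\yd{\ku G}$ be finite-dimensional and semisimple. Then $\GK\toba(V)<\infty$ if and only if each connected component of $V$ is
\begin{itemize}[leftmargin=*,label=$\circ$]
\item one-dimensional, or of diagonal type and in the list of \cite{H}; or
\item as in Example \ref{exa:list}; or
\item one of the tuples listed in \cite{HV,HV2}.
\end{itemize}
If $G$ is finitely generated, then $\GK\toba(V)\#\ku G<\infty$ if and only if, in addition, $G$ is nilpotent-by-finite.
\end{coro}

\pf
A component $W$ with $G_W$ abelian is of diagonal type. By \cite{AGI}, its Nichols algebra has finite $\GK$ exactly when its root system is finite. The other components are covered by Theorem \ref{thm:main}. The last claim follows from Gromov's theorem and the equality $\GK\toba(V)\#\ku G=\GK\toba(V)+\GK\ku G$, valid for finite-dimensional $V$; see \cite[\S2.2]{A}.
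\epf

\begin{coro}\label{cor:finite}
Let $G$ be a finite solvable group and let $V\in\yd{\ku G}$ be finite-dimensional. Then $\GK\toba(V)<\infty$ if and only if $V=V_0\oplus V_1$ over $G_V$, where
\begin{itemize}[leftmargin=*,label=$\circ$]
\item $V_0$ is of diagonal type with $q_{ii}=1$ and $q_{ij}q_{ji}=1$ for all $i,j$;
\item $c^2=\id$ on $V_0\ot V_1$, and $\dim\toba(V_1)<\infty$.
\end{itemize}
In this case $\toba(V)$ is Noetherian and $\GK\toba(V)=\dim V_0$. If moreover $|G|$ is odd, then $V$ is of diagonal type.
\end{coro}

\pf
Consider a component of diagonal type and dimension $\geq2$ with finite root system. None of its reflections has a vertex labelled by 1, since in characteristic 0 the reflection at such a vertex would not exist. All labels are roots of unity, so its Nichols algebra is finite-dimensional. Thus Corollary \ref{cor:solvable} gives the decomposition. Conversely, given such a decomposition, $\toba(V)$ is a finite module over the quantum affine space $\toba(V_0)$.

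Suppose that $x,y\in\supp V$ do not commute, and let $H=\langle x,y\rangle$. If they are not conjugate in $H$, then one of their classes in $H$ has two elements, by Theorems \ref{thm:main} and \ref{thm:HV}(b). If they are conjugate in $H$, then by Theorem \ref{thm:simple} either $x$ has the eigenvalue $-1$ or its class in $H$ has four elements. In every case $|G|$ is even.
\epf

\begin{coro}
Conjecture 1.13 of \cite{A} is true: the Nichols algebra of a finite rack of type C with a faithful cocycle has infinite $\GK$.
\end{coro}

\pf
Let $R\sqcup S$ be a subrack as in the definition of type C. The corresponding braided subspace is a Yetter-Drinfeld module over a group generated by the two non-commuting conjugacy classes $R$ and $S$. Take composition factors with these supports. If the $\GK$ were finite, then Lemma \ref{lem:prim} and Theorems \ref{thm:main} and \ref{thm:HV}(b) would give $\min\{|R|,|S|\}\leq2$ and $\max\{|R|,|S|\}\leq4$. This contradicts the definition.
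\epf

\section{Conclusions}\label{sec:concl}

\subsection{Pointed Hopf algebras}
Let $H$ be a pointed Hopf algebra with $\GK H<\infty$ and $G(H)$ solvable. Since $\GK\gr H\leq\GK H$, Lemma \ref{lem:prim} and Corollary \ref{cor:solvable} determine the possible families of composition factors of the finite-dimensional submodules of its infinitesimal braiding. When $G(H)$ is finite, they determine these submodules themselves. Corollary \ref{cor:finite} also confirms, for Nichols algebras over finite solvable groups, one implication of the conjecture relating finite $\GK$ and Noetherianity in \cite{AHV2}.

\subsection{Non-semisimple modules}
Over infinite groups we do not decide which non-split extensions of the modules in Corollary \ref{cor:solvable} have Nichols algebras of finite $\GK$. This question contains the problem of pale blocks over abelian groups discussed in \cite{A}.

\subsection{Non-solvable groups}
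For semisimple modules exactly one case is left: $V$ is simple, $G=G_V$ is not abelian, and $G/Z^*(G)$ has no non-trivial solvable normal subgroup. The proof of Theorem \ref{thm:main} reduces it to finite groups. It includes the transpositions in $\Sb_n$, $n\geq5$, whose Nichols algebras were recently shown to be infinite-dimensional for $n\geq6$ \cite{AAHLRV}. Lemma \ref{lem:jump} holds in this case too, and Theorem \ref{thm:main} restricts the subracks. We expect that finite $\GK$ again forces finite dimension, but we have not proved it.

\end{document}
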